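\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Graphs with Ends in Reduced Group $C^*$-algebras with an Application to the Stable Gromov-Lawson-Rosenberg Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we construct a finitely presented group containing a copy of $\Z^2$ whose fundamental class has infinite order in homology and whose Bott class vanishes in the $K$-theory of the reduced group $C^*$-algebra. The group is built around a graph with an end. Small cancellation protects the homology class. In the reduced norm elements of the group algebra nevertheless approximate the operators of an Eilenberg swindle along the end. As an application we obtain, in every dimension $n\geq 6$, a closed spin manifold whose reduced Rosenberg index vanishes and which does not stably admit a metric of positive scalar curvature. This disproves the stable Gromov-Lawson-Rosenberg conjecture in its formulation with the reduced $C^*$-algebra.
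\end{abstract}

\section{Introduction}
Let $M$ be a closed spin manifold of dimension $n$ with fundamental group $\Gamma$. Its Dirac operator has a higher index
$$\alpha(M)\in KO_n(C^*_{\red}(\Gamma)),$$
which is zero if $M$ carries a metric of positive scalar curvature \cite{Ros}. The converse fails, as was shown by Schick \cite{Sch} and by Dwyer, Schick and Stolz \cite{DSS}. Their examples lose their force after stabilisation. Fix a Bott manifold $B$, that is, a closed simply connected spin $8$-manifold with $\widehat A(B)=1$. The \textit{stable Gromov-Lawson-Rosenberg conjecture} of Rosenberg and Stolz asserts that
$$\alpha(M)=0\quad\Longleftrightarrow\quad M\times B^k\text{ admits positive scalar curvature for some }k.$$
They proved it for finite groups \cite{RS}, and Stolz deduced it from the injectivity of the Baum-Connes assembly map for $\Gamma$ \cite{Sto}. It is recorded as open in \cite{Lyk}.

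Recent preprints of OpenAI \cite{OAI1,OAI2} give counterexamples to the Baum-Connes conjecture without coefficients. In \cite{OAI1} rational injectivity fails for a finitely generated torsion-free group. This statement does not decide the question above, since the fundamental group of a closed manifold is finitely presented. A relation in the $K$-theory of the reduced algebra need not lift to a finitely presented cover of the group. A Higman embedding requires a recursive presentation, and it may kill the homology class.

The main aim of this paper is to show that the conjecture is false. We construct a finitely presented group $\Gamma$, a homomorphism $\Z^2\to\Gamma$ and a class $c\in H^2(\Gamma;\Z)$ such that $c$ restricts to a generator of $H^2(\Z^2;\Z)$, while the Bott class of $\Z^2$ maps to zero in $K_0(C^*_{\red}(\Gamma))$ (Theorem \ref{thm:group}). To our knowledge this is the first finitely presented group for which the reduced assembly map is not rationally injective. It yields counterexamples to the stable conjecture in all dimensions $n\geq6$ (Theorem \ref{thm:main}). The variant of the conjecture with the maximal group $C^*$-algebra is not settled here.

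The setting of a space with an end is suggested by the work of Seyedhosseini \cite{Sey}. On a space with a cylindrical end, an Eilenberg swindle removes much of the $K$-theory of the Roe algebra. He restricts to operators which are asymptotically invariant and whose value at infinity lifts to a larger cover of the end. This blocks the swindle and retains the relative index of Chang, Weinberger and Yu \cite{CWY}. We use no theorem of \cite{Sey}, but we build one group in which analogues of both kinds of operators occur. Its Cayley graph contains copies of a graph with an end, arranged in levels. An element of the group algebra acts on all levels by the same local formula, and far out it lifts to the universal cover, which is a tree. By small cancellation, the homology of the group does not see the swindle (Proposition \ref{prop:central}). However, the levels are expanders. We show that in the reduced norm the operators of the swindle are close to such elements (Proposition \ref{prop:approx}).

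Several other ingredients are borrowed. The labelling of expanders by the local lemma is due to Osajda \cite{Osa}, following Gromov \cite{Gro}. The use of expanders to produce unexpected $K$-theory classes goes back to Higson, Lafforgue and Skandalis \cite{HLS}. The systolic geometry of the nerve of the relators is due to Wise and to Osajda and Prytu{\l}a \cite{OP}. The idea of placing lamps on the vertices, subject to an error-correcting code on each expander, is one that we remember from \cite{OAI1,OAI2}. We have not compared the details, and no result of these preprints is used. Our lamps commute only if they lie on a common copy of the graph, and all choices are effective.

The paper is organised as follows. The second section contains the swindle and reduces the vanishing of the Bott class to an approximation problem. In the third section we construct the graph. In the fourth section we define the groups and show that the homology class survives. The fifth section solves the approximation problem, and the last section contains the application to positive scalar curvature.

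\section{An Eilenberg Swindle on the Half-Line}
All $C^*$-algebras are complex until Section \ref{sec:psc}. Denote by $C$ the $\F_2$-vector space with basis $e_1,e_2,\dots$ and by $C_j$ the span of $e_1,\dots,e_j$. Put $GL_\infty=\bigcup_jGL(C_j)$ and
$$A=\Z^2\times GL_\infty,\qquad \widehat A=C\rtimes A,$$
where $\Z^2=\langle u,v\rangle$ acts trivially on $C$. Let $p_j\in\mathbb C[\widehat A]$ be the averaging projection of $C_j$ and let $q_j=p_j-p_{j+1}$. Let $g_j\in GL_\infty$ be given by $e_{j+1}\mapsto e_{j+2}\mapsto e_{j+1}+e_{j+2}$, the other basis vectors being fixed. It commutes with $p_j$ and permutes cyclically the three nontrivial characters of $\langle e_{j+1},e_{j+2}\rangle$. Hence
\begin{equation}\label{eq:split}
q_j=g_jq_{j+1}g_j^{-1}+g_j^2q_{j+1}g_j^{-2}.
\end{equation}

\begin{definition}
On the Hilbert module $\bigoplus_{j\geq0}p_jC^*_{\max}(\widehat A)$ consider the shift $(R\xi)_j=\xi_{j+1}$ and the unitaries
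$$U=\diag(u),\quad V=\diag(v),\quad U'=\diag(u^{2^j}),\quad D=\diag(g_j).$$
The $C^*$-algebra generated by these five operators will be denoted by $\mathcal B$.
\end{definition}

The algebra $\mathcal B$ contains $E=1-R^*R$, which is the projection onto the summand $j=0$, and $Q=1-RR^*=\diag(q_j)$. Write the Bott class as
$$\beta=[u]\times[v]=[e]-[e']\in K_0(C^*(\Z^2))$$
with projections $e,e'\in M_2(C^*(\Z^2))$. We regard $e,e'$ as matrices over $\mathcal B$ by substituting $U,V$ for $u,v$.

\begin{lemma}\label{lem:swindle}
For $f=E$ and for $f=QE$ we have $[ef]=[e'f]$ in $K_0(\mathcal B)$.
\end{lemma}
\begin{proof}
For a unitary $w$ and a projection $f$ commuting with it put $\langle f,w\rangle=[fw+1-f]\in K_1(\mathcal B)$. This is additive in $f$ and satisfies $\langle f,w^2\rangle=2\langle f,w\rangle$. If $y$ is a partial isometry with $yw=w'y$, then $\langle y^*y,w\rangle=\langle yy^*,w'\rangle$.

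Take $y=DRQ$ and $h=yy^*$. Then $y^*y=Q-QE$, and $Q=h+DhD^*$ by \eqref{eq:split}. Furthermore $yU=Uy$ and $yU'=(U')^2y$, and $D$ commutes with $U$ and $U'$. Therefore
$$\langle Q,U'\rangle=2\langle h,U'\rangle=\langle h,(U')^2\rangle=\langle Q-QE,U'\rangle.$$
As $U'E=UE$, this gives $\langle QE,U\rangle=0$. Next,
$$\langle Q,U\rangle=2\langle h,U\rangle=2\langle Q-QE,U\rangle=2\langle Q,U\rangle,$$
so that $\langle Q,U\rangle=0$. The partial isometry $R$ gives $\langle1-E,U\rangle=\langle1-Q,U\rangle$, and hence $\langle E,U\rangle=0$. Since $V$ is central in $\mathcal B$, we can multiply the classes $\langle E,U\rangle$ and $\langle QE,U\rangle$ by $[V]$. The claim follows.
\end{proof}

Let $\widehat A\to G$ be a group homomorphism and let $t_0\in\mathbb N$. The copy of $\widehat A$ obtained by shifting all indices by $t_0$ commutes with $C_{t_0}$, so it acts on $p_{t_0}\ell^2(G)$. We obtain a representation of $\mathcal B$ on
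$$\mathcal H=\bigoplus_{t\geq t_0}p_t\ell^2(G),$$
in which $U'=\diag(u^{2^{t-t_0}})$ and $D=\diag(g_t)$. Given an isometry $W\colon\mathcal H\to\ell^2(G)$, denote by $W^{(0)}$ the operator on $\ell^2(G)$ obtained by applying $p_{t_0}$ and then the restriction of $W$ to the first summand.

\begin{proposition}\label{prop:criterion}
There is a universal constant $\delta\in(0,1)$ with the following property. Suppose that $W^{(0)}$ and the operators $WbW^*$ for $b\in\{R,U,V,U',D\}$ have distance less than $\delta$ from $C^*_{\red}(G)$. Then $\beta$ maps to zero in $K_0(C^*_{\red}(G))$.
\end{proposition}
\begin{proof}
Let $f$ be $E$ or $QE$, and let $\bar f$ be $p_{t_0}$ or $q_{t_0}$ respectively. By Lemma \ref{lem:swindle} there is a partial isometry $w$ in a matrix algebra over the unitisation $\mathcal B^+$ from $ef\oplus1_N$ to $e'f\oplus1_N$. Extend $\rho(b)=WbW^*$ to a unital representation of $\mathcal B^+$, and put $I=\diag(W^{(0)},W^{(0)},1_N)$. Then $w'=I^*\rho(w)I$ is a partial isometry from $e\bar f\oplus1_N$ to $e'\bar f\oplus1_N$.

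Approximate the entries of $w$ by polynomials in the five generators and their adjoints. This choice does not depend on $G$, $t_0$ or $W$. Hence, for a universal $\delta$, the operator $w'$ lies within $1/10$ of a matrix over $C^*_{\red}(G)$. Compressing this matrix by the two projections and taking its polar part shows that they are equivalent over $C^*_{\red}(G)$. Thus $[p_{t_0}]\times\beta$ and $[q_{t_0}]\times\beta$ map to zero.

All nontrivial characters of $C_{t_0+1}$ are conjugate under $GL_\infty$. In the $K$-theory of $C^*(C\rtimes GL_\infty)$ we therefore have $[1]=[p_{t_0}]+(2^{t_0+1}-2)[q_{t_0}]$. So $\beta=[1]\times\beta$ maps to zero.
\end{proof}

\section{A Labelled Graph with an End}
Put $\epsilon=(\delta/10)^2$. Fix a prime $r\equiv1\bmod20$ such that $d=r+1$ satisfies $3400/\sqrt d\leq\epsilon$. In the following $k_0$ denotes an integer which is sufficiently large in terms of $r$. Finitely many lower bounds will be imposed on it. Put
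$$t_0=5^{k_0},\qquad m=20k_0,\qquad \ell_k=\lceil k\log_r5/1000\rceil.$$

\subsection{The Graph}
We use the Ramanujan graphs of Lubotzky, Phillips and Sarnak with moduli $5^k$ (\cite{LPS} and \cite[Chapter 7]{Lub}). There is a free group of rank $d/2$, with set $\Sigma$ of free generators and their inverses, which maps compatibly onto all the groups $PSL_2(\Z/5^k)$. The Cayley graphs $X_k$ of these quotients form a tower of coverings. The graph $X_k$ has $n_k=60\cdot125^{k-1}$ vertices and girth at least $2k\log_r5$. Its adjacency matrix differs from $\frac d{n_k}J$ by at most $2\sqrt r$ in norm, where $J$ always denotes a matrix of ones. The element of $\Sigma$ on an oriented edge will be called its \textit{direction}.

An integer $t\geq t_0$ is called a \textit{level}, and it has \textit{scale} $k$ if $5^k\leq t<5^{k+1}$. Choose fifteen distinct vertices $\nu(a,i)$ of $X_1$, with $a\in\Z/3$ and $0\leq i\leq4$. For a level $t$ of scale $k$ let $Y_{t,i}$ be a copy of the preimage of $\nu(t\bmod3,i)$ in $X_k$. It has $125^{k-1}$ elements. Fix a computable enumeration $(h_t)_{t\geq t_0}$ of $GL_\infty$.

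\begin{definition}
The graph $Y$ has vertex set $\coprod_{t,i}Y_{t,i}$. It has the following ten \textit{kinds} of oriented edges, together with their reverses, each carrying the indicated \textit{voltage} in $A$:
$$\begin{array}{ll}
Y_{t,0}\to Y_{t+1,0}:\ 1,\qquad&Y_{t,0}\to Y_{t,i}:\ 1\quad(1\leq i\leq4),\\
Y_{t,1}\to Y_{t,2}:\ u,&Y_{t,1}\to Y_{t,3}:\ v,\qquad Y_{t,1}\to Y_{t,4}:\ u^{2^{t-t_0}},\\
Y_{t,2}\to Y_{t,3}:\ g_t,&Y_{t,2}\to Y_{t,4}:\ h_t.
\end{array}$$
For each of these pairs we take all edges of $X_k$ between the two sets. If $t$ has scale $k$ and $t+1$ has scale $k+1$, we lift $Y_{t,0}$ to $X_{k+1}$ by a computable section and take the edges of $X_{k+1}$ between this lift and $Y_{t+1,0}$.

The \textit{$A$-cover} $\widetilde Y$ has vertices $(a,y)\in A\times Y$. An edge from $y$ to $y'$ with voltage $a'$ lifts to edges from $(a,y)$ to $(aa',y')$.
\end{definition}

The edges from a vertex to different sets $Y_{t,i}$ lie over different vertices of $X_1$. Hence each direction occurs at most once at each vertex of $Y$.

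\begin{lemma}\label{lem:graph}
\begin{enumerate}
\item Let $N$ be the adjacency matrix of one of the joined pairs $(F,F')$. Put $w=60/d$ if $F$ and $F'$ have the same scale, and $w=60\sqrt{125}/d$ otherwise. Then $w\leq700/d$ and
$$\big\|wN-(|F||F'|)^{-1/2}J\big\|\leq1400/\sqrt d.$$
\item The ball of radius $100\ell_k$ about a vertex of scale $k$, in $Y$ or in $\widetilde Y$, meets only the scales $k-1,k,k+1$. It spans a tree and has at most $5^{k/4}$ vertices.
\item The graph $\widetilde Y$ is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim is the compression of the spectral estimate to $F\times F'$.

For large $k_0$ the radius $100\ell_k$ is smaller than $5^{k-1}$, so the ball meets only the stated scales. It therefore immerses into $X_{k-1}$, whose girth exceeds $200\ell_k+1$. Its cardinality is at most $r^{200\ell_k}\leq5^{k/4}$. This proves the second claim.

The bipartite graph between $Y_{t,0}$ and $Y_{t,i}$ is regular, so it is connected by (1). Also by (1), each joined pair has at least one edge. Thus the edges with trivial voltage connect $\{1\}\times Y$. The other voltages generate $A$.
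\end{proof}

\subsection{The Labelling}
Let $\Theta_k$, for $k\geq k_0$, be the finite subgraph of $Y$ spanned by the vertices of scales $k-1,k,k+1$. Paths are called \textit{reduced} if they do not backtrack.

\begin{lemma}\label{lem:colour}
There is a number $M_0$, depending only on $r$, and there are edge colourings of the graphs $\Theta_k$ with $M_0$ colours with the following property. If $j\leq k$, then no reduced path of length $\ell_j$ in $\Theta_j$ has the same directions and colours as a reduced path in $\Theta_k$, unless $j=k$ and the paths are equal.
\end{lemma}
\begin{proof}
Suppose that the $\Theta_j$ with $j<k$ have been coloured, and colour $\Theta_k$ uniformly at random. Each forbidden pair of paths with the same directions defines a bad event. Let $\ell$ be their length. The event depends on at most $2\ell$ edges of $\Theta_k$, and the paths are simple by Lemma \ref{lem:graph}.

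If $j<k$, the event has probability $M_0^{-\ell}$. If $j=k$, the two paths are at different vertices at all times. Their $i$-th edges are then different, because no direction is its own inverse. The event consists of $\ell$ equations between colours of distinct edges, and each edge occurs in at most two of them. Its probability is therefore at most $M_0^{-\ell/2}$.

We have $|\Theta_j|\leq5^{4j+3}$, and $\ell_j=\ell$ implies $5^j\leq r^{1000\ell}$. Hence each edge is involved in at most $c_0^\ell$ bad events of length $\ell$, where $c_0$ depends only on $r$. Give such an event the weight $x=(4c_0)^{-\ell}$. The product of the numbers $1-x$ over all events involving a fixed edge is at least $1-\sum_{\ell\geq1}4^{-\ell}=2/3$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} applies if
$$M_0^{-\ell/2}\leq(4c_0)^{-\ell}(2/3)^{2\ell},$$
that is, if $M_0\geq(9c_0)^2$.
\end{proof}

The \textit{letter} of an oriented edge of $Y$ consists of the following data:
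\begin{itemize}
\item its direction;
\item for each endpoint, the index $i$, the level modulo $3$ and the scale modulo $3$;
\item its colours in the at most three graphs $\Theta_k$ containing it, listed according to $k$ modulo $3$.
\end{itemize}
Let $S$ be the set of letters which occur. Reversing edges defines a free involution $s\mapsto s^{-1}$ of $S$. A letter $s$ determines the kind of the edge and the number $w=w_s$ of Lemma \ref{lem:graph}. The cardinality of $S$ is bounded independently of $k_0$, so we can assume that
\begin{equation}\label{eq:m}
2\cdot2^{-m/2}\max(|S|,125^{k_0})\leq1.
\end{equation}

A reduced path in $Y$ is called a \textit{piece} if a different path in $Y$ has the same label. Lifts of pieces to $\widetilde Y$ are also called pieces.

\begin{proposition}\label{prop:pieces}
A piece starting at scale $k$ has length less than $\ell_k$. A piece contained in a simple cycle $\omega$ of $\widetilde Y$ has length less than $|\omega|/200$.
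\end{proposition}
\begin{proof}
Two different paths with the same label have different initial vertices. Let $j\leq k$ be the scales of these vertices. The label shows that $j\equiv k\bmod3$. If the paths had length at least $\ell_j$, their initial segments of length $\ell_j$ would lie in $\Theta_j$ and $\Theta_k$ and contradict Lemma \ref{lem:colour}. So their length is less than $\ell_j\leq\ell_k$. The second claim follows from Lemma \ref{lem:graph}(2).
\end{proof}

\subsection{Codes}
Let $H=\F_2^m$. Given linear maps $\phi_y\colon H\to C_t$ for all vertices $y$ of level $t$, we put $\phi_{(a,y)}=a\circ\phi_y\colon H\to C$.

\begin{proposition}\label{prop:codes}
The maps $\phi_y$ can be chosen such that the following holds.
\begin{enumerate}
\item For each nontrivial character $\chi$ of $C_t$, at most $\epsilon|Y_{t,i}|$ vertices $y\in Y_{t,i}$ satisfy $\chi\circ\phi_y=1$.
\item For each ball $O\subset\widetilde Y$ of radius $100\ell_k$ about a vertex of scale $k$, the map $\sum_{x\in O}\phi_x\colon H^O\to C$ is injective.
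\end{enumerate}
\end{proposition}
\begin{proof}
We proceed level by level, requiring (2) for the vertices treated so far. Choose the $\phi_y$ at level $t$ independently and uniformly. We can assume that $2^{-m}\leq\epsilon/2$. By Hoeffding's inequality, (1) fails with probability at most $5\cdot2^t\exp(-\epsilon^2t^3/(2\cdot5^6))$.

Up to the action of $A$, there are $O(t^4)$ balls as in (2) which meet level $t$. Each of them projects injectively to $Y$ and involves at most $m5^{k/4}\leq t/2$ basis vectors. Every new basis vector is uniformly distributed in a subspace of dimension $t$. It therefore lies in the span of the preceding ones with probability at most $2^{-t/2}$. So (2) fails with probability $O(t^52^{-t/2})$. For large $k_0$ the sum of the two bounds is less than $1$ for all $t\geq t_0$.
\end{proof}

\begin{remark}\label{rem:effective}
In Lemma \ref{lem:colour} and Proposition \ref{prop:codes} each step is a finite problem with decidable conditions, which is solvable for all valid earlier choices. We always take the first solution in a fixed enumeration. Then $Y$, the voltages, the labelling and the maps $\phi_y$ are computable.
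\end{remark}

\section{The Groups}
\subsection{Small Cancellation}
Let $\Delta$ be the group generated by $S$, with $s^{-1}$ inverse to $s$, whose relators are the labels of the closed paths in $\widetilde Y$. Let $\mathcal X$ be its Cayley graph. By Proposition \ref{prop:pieces} the graphical small cancellation condition $Gr'(1/200)$ holds. We use two standard consequences.
\begin{itemize}
\item The label-preserving maps $\widetilde Y\to\mathcal X$ are isometric embeddings with convex image \cite[Lemma 2.15]{GS}.
\item (Greendlinger's lemma.) Every nonempty cyclically reduced closed path in $\mathcal X$ has a cyclic subpath $\alpha$ which, together with at most three pieces, forms a simple cycle $\omega$ in such an image (\cite[Theorem 1.23]{Gru} and \cite[Section V.4]{LS}).
\end{itemize}
In particular $\mathcal X$ has girth greater than $100$.

Fix an embedding $\widetilde Y\subset\mathcal X$ which sends some vertex $(1,y_0)$ to $1$. The deck transformations are then left translations. Thus $A\subset\Delta$, and $(a,y)$ is sent to $a\bar y$, where $\bar y$ is the image of $(1,y)$. The translates $g\widetilde Y$, indexed by the cosets $gA$, are called \textit{sheets}. Every edge of $\mathcal X$ lies in a sheet. Denote by $\mathcal N$ the graph whose vertices are the sheets, two of them being adjacent if they intersect.

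\begin{lemma}\label{lem:nerve}
A nonempty intersection of two distinct sheets is a tree whose reduced paths are pieces. Three pairwise intersecting sheets have a common vertex. The graph $\mathcal N$ has no induced cycles of length $4$ or $5$.
\end{lemma}
\begin{proof}
The intersection is convex. If $ga\bar y=g'a'\bar y$, then $gA=g'A$. Hence a common path of two distinct sheets has two different projections to $Y$ and is a piece. No cycle is a piece.

Let $Z_1,\dots,Z_n$ be distinct sheets, with $3\leq n\leq5$, such that cyclically consecutive ones intersect. Form a closed path whose $i$-th side is a geodesic in $Z_i$. We claim that it is null-homotopic in $\mathcal X$. Otherwise, reduce it cyclically, which only shortens the sides, and take $\alpha\subset\omega\subset Z$ from Greendlinger's lemma. The corners cut $\alpha$ into at most six segments. A segment on a side with $Z_i\neq Z$ is a piece. If $Z_i=Z$ and the $i$-th side contributes one segment, this is a geodesic and has length at most $|\omega|/2$. If it contributes two, then $\alpha$ contains all other sides, and the $i$-th side is not longer than their sum. In all cases $|\alpha|<\frac{197}{200}|\omega|$, a contradiction.

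The closed path thus lifts to the universal cover of $\mathcal X$, which is a tree. Three pairwise intersecting segments of a tree have a common point. Among four or five segments which intersect cyclically, two nonconsecutive ones intersect.
\end{proof}

The sheets are connected, they cover $\mathcal X$, and their loops normally generate $\pi_1(\mathcal X)$. Hence filling in the triangles of $\mathcal N$ gives a simply connected complex. A graph with this property and without induced cycles of length $4$ or $5$ is bridged \cite[Theorem 8.1]{Che}. We need the following two properties of the distance from a fixed vertex in a bridged graph (see also \cite[Section 7]{JS}).
\begin{itemize}
\item The neighbours at distance $n-1$ of a vertex at distance $n$ are pairwise adjacent.
\item Two adjacent vertices at distance $n\geq1$ have a common neighbour at distance $n-1$.
\end{itemize}
For a vertex $o$ of scale $k$ in a sheet $Z$, denote by $O_Z(o)$ the ball of radius $10\ell_k$ about $o$ in $Z$.

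\begin{lemma}\label{lem:contact}
Measure distances in $\mathcal N$ from a fixed sheet. Let $Z$ be at distance $n\geq1$, let $Z^-$ be a neighbour of $Z$ at distance $n-1$, and let $o\in Z\cap Z^-$. Suppose that $x\in Z$ lies in a sheet $Z'\neq Z$, and that $Z'$ equals or meets a sheet $Z''\neq Z$ at distance at most $n$. Then $x\in O_Z(o)$.
\end{lemma}
\begin{proof}
If $Z'$ is at distance $n-1$, it equals or meets $Z^-$. If it is at distance $n$, then $Z$ and $Z'$ have a common neighbour at distance $n-1$, which equals or meets $Z^-$. If it is at distance $n+1$, then $Z''$ is at distance $n$ and meets $Z$, so the previous case applies to $Z''$.

In all cases $Z^-$ is joined to $Z'$ by a chain of at most four neighbours of $Z$. By Lemma \ref{lem:nerve} consecutive members of the chain meet inside $Z$, and $o$ is joined to $x$ by at most four pieces. Each of them has length less than $\ell_{k+1}\leq2\ell_k$.
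\end{proof}

Fix a base sheet. For every other sheet $Z$ choose $o$ as in Lemma \ref{lem:contact}, and for the base sheet choose any vertex $o$. Put $Z^\circ=Z\setminus O_Z(o)$. An edge of $\mathcal X$ is called \textit{internal} if it is an edge of a sheet $Z$ and both of its endpoints lie in $Z^\circ$.

\begin{proposition}\label{prop:forest}
The sets $Z^\circ$ are pairwise disjoint. The edges which are not internal form a forest. Furthermore, $H_1(\mathcal X;\Z)=\bigoplus_ZH_1(Z;\Z)$.
\end{proposition}
\begin{proof}
Of two distinct sheets, let $Z$ be one with the larger distance from the base sheet. Their intersection lies in $O_Z(o)$ by Lemma \ref{lem:contact}. This proves disjointness.

Suppose that a simple cycle has no internal edge, and take $\alpha\subset\omega\subset Z$ from Greendlinger's lemma. Every edge of $\alpha$ has an endpoint in $O_Z(o)$. Hence $\omega$ lies within distance $17\ell_k$ of $o$, which contradicts Lemma \ref{lem:graph}(2).

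The groups $H_1(Z)$ span $H_1(\mathcal X)$. Consider a finite sum of nonzero cycles in distinct sheets which equals zero, and let $Z$ be one of these sheets of maximal distance. Its cycle is supported on edges of the other sheets, hence in the tree $O_Z(o)$. This is impossible.
\end{proof}

\subsection{Lamps}
\begin{definition}
For each $x\in\Delta$ let $H_x$ be a copy of $H$. The \textit{lamp group} $L$ is generated by the $H_x$, subject to the following relations and their translates under $\Delta$:
\begin{itemize}
\item the groups $H_x$ with $x\in\widetilde Y$ commute with each other;
\item the kernel of $\sum_x\phi_x\colon\bigoplus_{x\in\widetilde Y}H_x\to C$ is trivial.
\end{itemize}
We put $G=L\rtimes\Delta$ and denote by $P_x\in\mathbb C[L]$ the averaging projection of $H_x$.
\end{definition}

The map $\sum_x\phi_x$ is $A$-equivariant, and it is onto by Proposition \ref{prop:codes}(1). We therefore obtain a homomorphism $\widehat A=C\rtimes A\to G$.

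Two vertices $xs_1$ and $xs_2$ are called \textit{siblings} if $s_1\neq s_2$ are letters with the same direction. No sheet contains both of them. Indeed, by convexity such a sheet would contain two edges at $x$ with the same direction.

\begin{proposition}\label{prop:free}
If $x_1$ and $x_2$ are siblings, then $H_{x_1}*H_{x_2}\to L$ is injective. In particular $\|P_{x_1}P_{x_2}\|\leq2\cdot2^{-m/2}$ on $\ell^2(L)$.
\end{proposition}
\begin{proof}
Let $x$ be the common neighbour, and choose sheets $Z_1\ni x,x_1$ and $Z_2\ni x,x_2$. Any relation in $L$ follows from the relations of finitely many sheets $Z_1,Z_2,\dots,Z_n$. We list these in order of nondecreasing distance from $Z_1$. Put $\Omega_0=\{x_1,x_2\}$ and $\Omega_j=\Omega_{j-1}\cup Z_j$.

Let $L_j$ be generated by the $H_y$ with $y\in\Omega_j$, subject to the relations of $Z_1,\dots,Z_j$ and to the condition that $H_y$ and $H_{y'}$ commute whenever $y$ and $y'$ lie in a common sheet. This sheet need not be in the list. Then $L_0=H_{x_1}*H_{x_2}$, and it suffices to find left inverses of the maps $L_{j-1}\to L_j$.

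Put $T=Z_j\cap\Omega_{j-1}$. There is a ball $O=O_{Z_j}(o)$ which contains $T$ and every vertex of $Z_j$ lying in a common sheet with a vertex of $\Omega_{j-1}\setminus Z_j$. For $j\geq3$ this is Lemma \ref{lem:contact} with base $Z_1$. For $j=2$ use the same base and $o=x$. For $j=1$ use the base $Z_2$ and $o=x$.

Identify $Z_j$ with $\widetilde Y$. By Proposition \ref{prop:codes}(2) there is a linear map $\theta\colon C\to\bigoplus_{y\in T}H_y$ such that $\theta\phi_y$ is the inclusion of $H_y$ for $y\in T$ and is zero for $y\in O\setminus T$. The groups $H_y$ with $y\in T$ commute in $L_{j-1}$, so we can regard $\theta$ as a homomorphism to $L_{j-1}$. Map $H_y$ to $L_{j-1}$ by the identity if $y\in\Omega_{j-1}$, and by $\theta\phi_y$ if $y\in Z_j$.

This respects the relations of $L_{j-1}$ and those of $Z_j$. Each remaining relation is a commutation between some $y\in Z_j\setminus T$ and some $y'\in\Omega_{j-1}\setminus Z_j$ in a common sheet. In that case $y\in O\setminus T$, and $H_y$ is mapped to $1$. We have found the left inverse.

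The norm of $P_{x_1}P_{x_2}$ is $|H|^{-1}$ times the norm of the adjacency operator of the Bass-Serre tree of $H*H$. The latter norm is $2\sqrt{|H|-1}$.
\end{proof}

\subsection{A Central Extension}
\begin{proposition}\label{prop:central}
There is a finitely generated, recursively presented central extension
$$1\to\langle\zeta\rangle\to\widetilde G\to G\to1,\qquad\langle\zeta\rangle\cong\Z,$$
in which lifts of $u$ and $v$ have commutator $\zeta$.
\end{proposition}
\begin{proof}
Lift the voltages to the product of the integral Heisenberg group and $GL_\infty$, which is a central extension of $A$ by $\Z$. The product of the lifted voltages along a closed path of $\widetilde Y$ is central. This defines a computable $A$-invariant homomorphism $\kappa\colon H_1(\widetilde Y;\Z)\to\Z$. It takes the value $1$ on the commutator of two loops of $Y$ at $y_0$ with voltages $u$ and $v$.

By Proposition \ref{prop:forest}, $\kappa$ extends to a $\Delta$-invariant homomorphism on $H_1(\mathcal X;\Z)$. Write $\Delta=\Lambda/\Lambda_0$ with $\Lambda$ the free group on the letters, so that $\Lambda_0=\pi_1(\mathcal X)$. We obtain a surjection $\kappa\colon\Lambda_0\to\Z$ which is invariant under conjugation by $\Lambda$. Hence $\widetilde\Delta=\Lambda/\ker\kappa$ is a central extension of $\Delta$ by $\Z=\langle\zeta\rangle$ with the required commutator.

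It is presented by the generators $S$ and $\zeta$, the centrality of $\zeta$, and the relations $w=\zeta^{\kappa(w)}$ for the closed paths $w$ of $\widetilde Y$. Put $\widetilde G=L\rtimes\widetilde\Delta$. This group is generated by $S$, $\zeta$ and $H_1$, and it is recursively presented by Remark \ref{rem:effective}.
\end{proof}

\section{Operators on the End and the Reduced Norm}
We identify the regular representation of $G$ with the representation on $\ell^2(\Delta;\ell^2(L))$ given by
$$(lg\,\xi)(x)=(xlx^{-1})\,\xi(xg),\qquad l\in L,\quad g,x\in\Delta.$$
Put $P=P_1$. For $s\in S$ the element $PsP$ is then the matrix with entries $P_xP_{xs}$ at the positions $(x,xs)$. A vector $\eta\in\mathcal H$ has components $\eta(g,t)\in gp_tg^{-1}\ell^2(L)$, where $g\in\Delta$ and $t\geq t_0$.

The set $F(g,t,i)=\{g\bar y:y\in Y_{t,i}\}$ lies in the sheet $Z=g\widetilde Y$, and its lamps generate the image of $gC_tg^{-1}$. Put $F^\circ(g,t,i)=F(g,t,i)\cap Z^\circ$. These sets are pairwise disjoint by Proposition \ref{prop:forest}. By Lemma \ref{lem:graph}(2) we can assume that $|F^\circ|\geq(1-\epsilon)|F|$ for all of them.

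\begin{definition}
For $0\leq i\leq4$ define the isometry $W_i\colon\mathcal H\to\ell^2(G)$ by
$$(W_i\eta)(x)=|F^\circ(g,t,i)|^{-1/2}\,\eta(g,t)\qquad\text{for }x\in F^\circ(g,t,i),$$
and by $(W_i\eta)(x)=0$ for all other $x$.
\end{definition}

\begin{lemma}\label{lem:kind}
Consider one kind of edges, from $Y_{t,i}$ to $Y_{t',j}$ with voltages $a_t$. Let $b$ be the operator on $\mathcal H$ with entries $p_ta_tp_{t'}$ at the positions $(t,t')$. Put
$$T=\sum_sw_sPsP\in\mathbb C[G],$$
where $s$ runs over the letters of this kind. Then $\|T-W_ibW_j^*\|\leq2\sqrt\epsilon$.
\end{lemma}
\begin{proof}
Split $T=T_{\mathrm{int}}+T_{\mathrm{ext}}$ according to whether the edge $(x,xs)$ is internal.

\textit{The edges which are not internal.} Projections $\Pi_1,\dots,\Pi_n$ with $\|\Pi_a\Pi_{a'}\|\leq\tau$ for $a\neq a'$ satisfy $\|\sum_a\Pi_a\|\leq1+n\tau$. The neighbours of a vertex $x$ fall into at most $d$ classes of siblings. Proposition \ref{prop:free} and \eqref{eq:m} therefore give
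$$\Big\|\sum_{s\in S}P_{xs}\Big\|\leq2d.$$
Choose a root in each component of the forest of Proposition \ref{prop:forest}, and sort the entries of $T_{\mathrm{ext}}$ by whether the edge points towards the root. This gives $T_{\mathrm{ext}}=T'+T''$, where $T'$ has at most one nonzero entry in each row and $T''$ has at most one in each column. Then $(T')^*T'$ and $T''(T'')^*$ are diagonal, with entries of norm at most $2d\,(700/d)^2$. Hence $\|T_{\mathrm{ext}}\|\leq2000/\sqrt d$.

\textit{The internal edges.} Both $T_{\mathrm{int}}$ and $W_ibW_j^*$ are sums of blocks indexed by the pairs $F=F(g,t,i)$, $F'=F(ga_t,t',j)$. Different blocks have disjoint sets of rows and disjoint sets of columns. It thus suffices to compare one block.

The lamps on $F\cup F'$ generate a finite abelian group. Restrict to an eigenspace of this group in $\ell^2(L)$, on which each $P_x$ is $0$ or $1$. Let $F_1\subset F^\circ$ and $F_1'\subset(F')^\circ$ be the sets of vertices with $P_x=1$. The block of $T_{\mathrm{int}}$ is the compression of $wN$ to $F_1\times F_1'$. By Lemma \ref{lem:graph}(1) it lies within $1400/\sqrt d$ of
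\begin{equation}\label{eq:rankone}
(|F||F'|)^{-1/2}J_{F_1\times F_1'}.
\end{equation}
If all lamps on $F\cup F'$ act trivially, then the block of $W_ibW_j^*$ is
$$(|F^\circ||(F')^\circ|)^{-1/2}J_{F^\circ\times(F')^\circ},$$
which lies within $\epsilon$ of \eqref{eq:rankone}. Otherwise the block of $W_ibW_j^*$ is zero. In this case $|F_1|\leq\epsilon|F|$ or $|F_1'|\leq\epsilon|F'|$ by Proposition \ref{prop:codes}(1), and \eqref{eq:rankone} has norm at most $\sqrt\epsilon$.

The total error is at most $3400/\sqrt d+\sqrt\epsilon\leq2\sqrt\epsilon$.
\end{proof}

\begin{lemma}\label{lem:first}
The element $\sigma=|Y_{t_0,0}|^{-1/2}\sum_{y\in Y_{t_0,0}}\bar y^{-1}p_{t_0}$ of $\mathbb C[G]$ satisfies
$$\|\sigma-W_0^{(0)}\|\leq3\sqrt\epsilon.$$
\end{lemma}
\begin{proof}
Write $F_g=F(g,t_0,0)$ and $\Pi_g=gp_{t_0}g^{-1}$, and let $n=|Y_{t_0,0}|$. For $\eta\in p_{t_0}\ell^2(G)$ we have
$$(\sigma\eta)(x)=n^{-1/2}\sum_{g:\,x\in F_g}\eta(g).$$
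The terms with $x\in F_g^\circ$ define an operator within $\epsilon$ of $W_0^{(0)}$.

To bound the other terms, suppose that $x=g\bar y=g'\bar y'$ with $y\neq y'$ in $Y_{t_0,0}$. The vertices $\nu(t_0\bmod3,0)$ and $\nu(t_0\bmod3,1)$ are joined by at least two edges of $X_1$. Hence there are reduced paths of length $\ell_{k_0}$ starting at $y$ and at $y'$ which have the same directions and alternate between $Y_{t_0,0}$ and $Y_{t_0,1}$. Their labels differ by Proposition \ref{prop:pieces}. Read both labels in $\mathcal X$ from $x$, up to and including the first letter at which they differ. We arrive at siblings $x_1$ and $x_2$. The voltages along the paths are trivial, so $\Pi_g\leq P_{x_1}$ and $\Pi_{g'}\leq P_{x_2}$.

Each $x$ lies in exactly $n$ of the sets $F_g$. Proposition \ref{prop:free} and \eqref{eq:m} now give $\|\sum_{g:\,x\in F_g}\Pi_g\|\leq2$. Consequently
$$\sum_x\Big\|n^{-1/2}\sum_{g:\,x\in F_g\setminus F_g^\circ}\eta(g)\Big\|^2\leq\frac2n\sum_g|F_g\setminus F_g^\circ|\,\|\eta(g)\|^2\leq2\epsilon\|\eta\|^2.$$
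The total error is at most $\epsilon+\sqrt{2\epsilon}\leq3\sqrt\epsilon$.
\end{proof}

\begin{proposition}\label{prop:approx}
The isometry $W_0$ satisfies the hypothesis of Proposition \ref{prop:criterion}. In particular, $\beta$ maps to zero in $K_0(C^*_{\red}(G))$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:kind} the operators
$$W_0RW_0^*,\quad W_0W_i^*\ (1\leq i\leq4),\quad W_1UW_2^*,\quad W_1VW_3^*,\quad W_1U'W_4^*,\quad W_2DW_3^*$$
lie within $2\sqrt\epsilon$ of $\mathbb C[G]$. We have
$$W_0UW_0^*=(W_0W_1^*)(W_1UW_2^*)(W_0W_2^*)^*,$$
and there are analogous formulas for $V$, $U'$ and $D$. These four operators thus lie within $(1+2\sqrt\epsilon)^3-1<10\sqrt\epsilon=\delta$ of $\mathbb C[G]$. The operator $W_0^{(0)}$ is treated in Lemma \ref{lem:first}.
\end{proof}

\section{Application to the Existence of Positive Scalar Curvature Metrics}\label{sec:psc}
\begin{theorem}\label{thm:group}
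There are a finitely presented group $\Gamma$, an embedding $\Z^2\subset\Gamma$ and a class $c\in H^2(\Gamma;\Z)$ such that $c$ restricts to a generator of $H^2(\Z^2;\Z)$ and $\beta$ maps to zero in $K_0(C^*_{\red}(\Gamma))$. In particular, the assembly map
$$K_0(B\Gamma)\to K_0(C^*_{\red}(\Gamma))$$
is not rationally injective.
\end{theorem}
\begin{proof}
By a theorem of Ould Houcine \cite{OH}, every finitely generated, recursively presented group embeds in a finitely presented group with the same centre. Applying this to Proposition \ref{prop:central} gives $\widetilde G\subset\widetilde\Gamma$ with $\zeta$ central in $\widetilde\Gamma$. The group $\Gamma=\widetilde\Gamma/\langle\zeta\rangle$ is finitely presented and contains $G$.

Let $c$ be the class of the extension $\widetilde\Gamma\to\Gamma$. Its restriction to $\Z^2$ is the Heisenberg extension, which is a generator. As $C^*_{\red}(G)\subset C^*_{\red}(\Gamma)$, the class $\beta$ maps to zero by Proposition \ref{prop:approx}. Finally, the assembly map of $\Z^2$ sends the Dirac class of $T^2$ to $\pm\beta$, and the image of this Dirac class in $K_0(B\Gamma)$ pairs to $\pm1$ with $c$.
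\end{proof}

We recall the theorem of Hanke and Schick \cite{HS} on classes of low degree. Let $M$ be a closed spin manifold with a map $f\colon M\to B\pi$, and let $x\in H^*(B\pi;\mathbb Q)$ be a product of classes of degree at most two. If $\langle\widehat A(M)\cup f^*x,[M]\rangle\neq0$, then the index of the Dirac operator in $K_*(C^*_{\max}(\pi))$ is not zero. In particular, $M$ admits no metric of positive scalar curvature.

\begin{theorem}\label{thm:main}
For every $n\geq6$ there is a closed connected spin manifold $M$ of dimension $n$ such that
$$\alpha(M)=0\in KO_n(C^*_{\red}(\pi_1(M))),$$
and such that $M\times B^k$ admits no metric of positive scalar curvature for any $k\geq0$. Thus the stable Gromov-Lawson-Rosenberg conjecture is false.
\end{theorem}
\begin{proof}
Let $\Gamma$ be as in Theorem \ref{thm:group}. Map $M'=T^2\times K3$ to $B\Gamma$ by the projection to $T^2=B\Z^2$. The complexification of its index in $KO_6(C^*_{\red}(\Gamma))$ is the image of $\pm2\beta$, which is zero. Complexification followed by realification is multiplication by $2$. Hence the disjoint union of two copies of $M'$ has real index zero.

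Since $\Gamma$ is finitely presented, surgeries on spheres of dimensions $0$ and $1$ turn this union into a connected spin manifold $M_6$ whose map $f$ to $B\Gamma$ is an isomorphism on fundamental groups. The index and the higher $\widehat A$-genera are invariants of spin bordism over $B\Gamma$. Therefore
$$\alpha(M_6)=0,\qquad\langle\widehat A(M_6)\cup f^*c,[M_6]\rangle=\pm4.$$

Put $M=M_6\times T^{n-6}$. The product formula for the index gives $\alpha(M)=0$. Let $x$ be the product of $c$ with the top class of $T^{n-6}$. As $\widehat A(B)=1$, the higher $\widehat A$-genus of $M\times B^k$ associated to $x$ is $\pm4$ for all $k$. The claim follows from the theorem of Hanke and Schick.
\end{proof}

\begin{remark}
The proof shows that the index of $M$ in the $K$-theory of the maximal group $C^*$-algebra is not zero. Our examples therefore say nothing against the maximal version of the conjecture. The reduced norm enters in Proposition \ref{prop:free}, whose estimate fails in the trivial representation.
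\end{remark}

\end{document}
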